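\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{On the low-energy light cone and the dispersion\\ of frustration-free Hamiltonians}
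\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that excitations of energy $E$ in a frustration-free Hamiltonian travel at speed $O(\sqrt E)$. The result holds on every graph, with any boundary conditions, for finite-range or exponentially decaying interactions, and with no assumption on gaps or correlations. With translation invariance, we show that the square root of the lower edge of every dynamical structure factor is Lipschitz at low energies, and that the same holds along every quasiparticle branch. This proves the quadratic dispersion conjecture of Masaoka, Soejima and Watanabe in the thermodynamic limit. It also follows that no non-trivial field of a relativistic or conformal field theory arises in a scaling limit with dynamical exponent $z<2$, in the bulk or on a boundary. The proof intertwines the many-body Hamiltonian with a non-negative one-body hopping operator.
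\end{abstract}

\section{Introduction, setup and main results}

\subsection{Introduction}

A Hamiltonian is frustration-free if it is a sum of non-negative local terms that annihilate a common state. The familiar gapless examples are slow. The magnons of the Heisenberg ferromagnet have energy of order $|k|^2$, and many other models are softer still. Ordinary gapless matter behaves differently: phonons, photons, Dirac fermions and the excitations of a conformal field theory keep a non-zero speed as their energy tends to zero. The question behind this work is whether frustration-freeness forbids all such excitations.

The general rigorous results so far concern the finite-size gap. Refining the method of Knabe \cite{Kna}, Gosset and Mozgunov \cite{GM} found that gaplessness forces the gap of open subsystems of size $l$ to be $O(l^{-2})$. This was developed in \cite{LM,Ans,LX}, and a divide-and-conquer approach was introduced in \cite{KL}. Lemm and Lucia \cite{LL} obtained the inverse-square law, up to logarithms, for all finite-range interactions on graphs with Euclidean geometry, and read it as an obstruction to conformal continuum limits. Masaoka, Soejima and Watanabe \cite{MSW2} derived it for arbitrary boundary conditions when the ground state has power-law correlations, using an inequality of Gosset and Huang \cite{GH}. They concluded that the low-lying spectrum of such a model is not that of a conformal field theory.

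Each of these theorems produces \emph{one} state of low energy. None of them constrains the other excitations. As stated, they allow a photon or a linear edge mode, provided that some softer state is present too. The corresponding statement about excitations is a conjecture of \cite{MSW1}: a gapless, translation-invariant, frustration-free Hamiltonian has quadratic or softer dispersion. It was proved there for nearest-neighbor spin-$\frac12$ models on cubic lattices, using the classification of Bravyi and Gosset \cite{BG}. Variational arguments cover certain modes that are created by a sum of local operators \cite{OFL,WKL,RWF}.

We prove a statement about the dynamics itself, valid for all models: \emph{at energy $E$, the light cone of a frustration-free Hamiltonian has slope $O(\sqrt E)$} (Theorem \ref{thm:cone}). This excludes relativistic fields from the continuum limit one at a time, whatever else is present at low energy (Corollary \ref{cor:limit}). With translation invariance we obtain the quadratic dispersion conjecture in the thermodynamic limit, separately for each local observable and each quasiparticle branch (Theorem \ref{thm:disp}). We also determine the energy-momentum spectrum of every gapless ergodic ground state: it is the whole half-space (Corollary \ref{cor:full}).

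The Detectability Lemma, on which \cite{GH,Ans,LL,MSW2} rely, compares the Hamiltonian with an auxiliary circuit in the sense of quadratic forms. Such a comparison controls gaps, but it does not carry over the time evolution or individual spectral measures. We use an exact identity instead. We construct a \emph{non-negative} operator $L$, which describes one particle hopping between overlapping interaction terms, and which is intertwined with the Hamiltonian. A particle with bounded hopping amplitudes and non-negative energy $E$ cannot move faster than a multiple of $\sqrt E$.

Several ideas come from elsewhere. The operator $L$ is an analogue of the Witten Laplacian on one-forms used by Helffer and Sj\"ostrand \cite{HS}. Its positivity is related to Knabe's observation \cite{Kna} that products of disjoint terms are non-negative, and to the Bochner identity for particle systems in \cite{BCDP}. The weighted estimates follow Combes and Thomas \cite{CT} and Davies \cite{Dav}. The passage from a light cone to the shape of the spectrum is modeled on Holmgren's uniqueness theorem and Borchers' double cone theorem \cite{Bor}.

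\subsection{Assumptions on the graph and the Hamiltonian}

Let $\Gamma$ be a countable set with a metric $\dist$, for instance a connected graph. No Euclidean embedding is needed. Let $\cX$ be the family of finite non-empty subsets of $\Gamma$, and let $\cH$ be a Hilbert space. To each $X\in\cX$ we attach a bounded operator $h_X$ on $\cH$.

\begin{assum}[Assumptions on the interaction]\label{as:int}
~
\begin{itemize}
\item[(i)] $h_X\geq0$, and $[h_X,h_Y]=0$ whenever $X\cap Y=\emptyset$.
\item[(ii)] There are $\mu>0$ and $0<J<\infty$ such that
\begin{equation}\label{eq:J}
\sum_{X\ni u}|X|\,e^{2\mu\diam X}\,\|h_X\|\leq J\qquad\text{for all }u\in\Gamma .
\end{equation}
\end{itemize}
\end{assum}

Every uniformly bounded finite-range interaction on a graph of bounded degree satisfies (ii). The terms need not be projections, and their non-zero eigenvalues need not be bounded below. All velocities will be measured by the constant
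\begin{equation}\label{eq:v}
v:=\frac{2\sqrt J}{\mu}.
\end{equation}

\begin{assum}[Assumption on the Hamiltonian]\label{as:ff}
The vectors $\psi$ with $\sum_X\ip{\psi}{h_X\psi}<\infty$ are dense in $\cH$, and there is a unit vector $\Omega$ with $h_X\Omega=0$ for all $X$.
\end{assum}

The sum defines a closed quadratic form on these vectors. We let $H=\sum_Xh_X$ be the associated self-adjoint operator. By monotone convergence of forms \cite{Sim}, it is the strong resolvent limit of the finite partial sums.

This setting includes finite spin systems with open, periodic or other frustration-free boundary conditions. It includes infinite spin systems in the GNS representation of a zero-energy state, where $H$ is the usual GNS Hamiltonian. It also includes lattice fermions with even interaction terms, and the generators of reversible Glauber dynamics. Assumptions \ref{as:int} and \ref{as:ff} are in force throughout.

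\begin{defn}
A vector $\psi$ is \emph{localized in} $S\in\cX$ if $h_X\psi=0$ whenever $X\cap S=\emptyset$. A function $f:\cX\to\R$ is \emph{slowly varying} if
\[
|f(X)-f(Y)|\leq\diam X+\diam Y\qquad\text{whenever }X\cap Y\neq\emptyset.
\]
\end{defn}

If $A$ is supported in $S$, then $A\Omega$ is localized in $S$. So are vectors created by string operators that commute with all terms not meeting $S$. Localized vectors belong to $\Dom H$. The basic example of a slowly varying function is $f(X)=\min\{\dist(X,S),r\}$.

\subsection{Main results}

For a complex time $\zeta$ with $\Re\zeta>0$, we set $T(\zeta):=|\zeta|^2/\Re\zeta$.

\begin{thm}[Low-energy light cone]\label{thm:cone}
~
\begin{itemize}
\item[(i)] Let $\psi\in\Dom H$, let $\psi_t=e^{-itH}\psi$, and let $f$ be bounded and slowly varying. Then
\begin{equation}\label{eq:speed}
\Big|\sum_Xf(X)\big(\ip{\psi_t}{h_X\psi_t}-\ip{\psi}{h_X\psi}\big)\Big|\leq v\,|t|\,\|H\psi\|\,\|H^{1/2}\psi\|.
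\end{equation}
If $\psi$ has spectral support in $[0,E]$, the right-hand side is at most $v\sqrt E\,|t|\,\ip{\psi}{H\psi}$.
\item[(ii)] Let $\psi$ and $\phi$ be localized in $S$ and $S'$, and let $r=\dist(S,S')$. For $\Re\zeta>0$,
\begin{equation}\label{eq:gauss}
\big|\ip{\phi}{(e^{-\zeta H}-1)\psi}\big|\leq|\zeta|\,J\sqrt{|S||S'|}\,\|\phi\|\|\psi\|\,
\exp\Big(-\frac12\min\Big\{\frac{r^2}{v^2T(\zeta)},\,\mu r\Big\}\Big).
\end{equation}
\end{itemize}
\end{thm}

Part (i) says that in \emph{any} state of energy at most $E$, the spatial distribution of the energy moves at speed at most $v\sqrt E$ in the transport metric. In part (ii), the choice $\zeta=E^{-1}+it$ damps the energies above $E$ and gives $T(\zeta)=E^{-1}+Et^2$. The signal is then confined to distances of order $v(E^{-1}+Et^2)^{1/2}$, as for a free non-relativistic particle.

For real $\zeta$, \eqref{eq:gauss} says that correlations at distance $r$ do not change before imaginary times of order $r^2$, up to logarithms. This has the following consequence. The space $M$ below stands for the continuum: Euclidean space, a torus, or the boundary of a half-space.

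\begin{cor}[No continuum dynamics with $z<2$]\label{cor:limit}
Let $M$ be a metric space without isolated points, and let $H_n$ be Hamiltonians as above with common constants $\mu$ and $J$. For $x\in M$, let $\psi_n(x)$ be localized in a set $S_n(x)$. Suppose that $\|\psi_n(x)\|$ and $|S_n(x)|$ grow at most polynomially in $n$, and that
\[
\liminf_{n\to\infty}n^{-1}\dist(S_n(x),S_n(y))>0\qquad\text{for }x\neq y.
\]
Let $0<t_n=O(n^z)$ with $z<2$. Assume that
\[
G(x,y;\tau)=\lim_{n\to\infty}\ip{\psi_n(x)}{e^{-\tau t_nH_n}\psi_n(y)}
\]
exists for $x\neq y$ and $\tau>0$, and extends continuously to $x=y$. Then $G$ does not depend on $\tau$.
\end{cor}

The relativistic case is $t_n\propto n$, with $\psi_n(x)$ a renormalized lattice field applied to the ground state. The Euclidean two-point function of a Wightman field is continuous for $\tau>0$. It is constant in $\tau$ only if the field creates no states of positive energy. With a unique vacuum, the field is then a multiple of the identity \cite{SW}. Hence no non-trivial relativistic field, massless or massive, is such a limit of frustration-free Hamiltonians. This holds even if the Hamiltonians are tuned with $n$, and even if softer modes are present.

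We turn to dispersion relations.

\begin{assum}[Translation invariance]\label{as:ti}
The group $\Z^D$, $D\geq1$, acts on $\Gamma$, and $\dist(u,u+x)\geq|x|$ for all $u\in\Gamma$ and $x\in\Z^D$, where $|x|$ is the Euclidean norm. There is a unitary representation $U_x=e^{-iP\cdot x}$ on $\cH$ with $U_xh_XU_x^*=h_{X+x}$.
\end{assum}

The dimension of $\Gamma$ may exceed $D$. For example, $\Gamma$ may be a half-plane, with translations along its edge. The momentum $P$ takes values in $\T^D=\R^D/2\pi\Z^D$.

For a localized vector $\psi$, let $s_\psi$ be the joint spectral measure of $(P,H)$ in $\psi$. For $\psi=A\Omega$ with invariant $\Omega$, this is the dynamical structure factor of $A$. We remove the ground state contribution and define the lower edge by
\begin{equation}\label{eq:nu}
d\nu_\psi(k,E)=E\,ds_\psi(k,E),\qquad\varepsilon_\psi(k)=\inf\{E:(k,E)\in\supp\nu_\psi\},
\end{equation}
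where $\inf\emptyset=\infty$. Let $\Sigma$ be the closure of the union of the sets $\supp\nu_\psi$, and let $\varepsilon(k)$ be its lower edge. In a GNS representation the localized vectors are dense, so $\Sigma$ is the joint spectrum of $(P,H)$ on $(\ker H)^\perp$.

Let $\cO\subset\T^D$ be open. A $C^1$ function $e:\cO\to(0,16J)$ is a \emph{quasiparticle branch} if, for each non-empty open $\cO'\subset\cO$, some $\nu_\psi$ gives positive mass to the graph of $e$ over $\cO'$. The branch may be embedded in a continuum.

\begin{thm}[Quadratic dispersion]\label{thm:disp}
Suppose that Assumption \ref{as:ti} holds.
\begin{itemize}
\item[(i)] For every localized $\psi$, the function $\min\{\sqrt{\varepsilon_\psi},4\sqrt J\}$ is $8v$-Lipschitz on $\T^D$. In particular, if $\varepsilon_\psi(k_0)=0$, then
\begin{equation}\label{eq:quad}
\varepsilon_\psi(k)\leq64v^2|k-k_0|^2\qquad\text{whenever }|k-k_0|<\mu/4.
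\end{equation}
The same statements hold for $\varepsilon$.
\item[(ii)] Every quasiparticle branch satisfies $|\nabla e|\leq8v\sqrt e$.
\end{itemize}
\end{thm}

If a GNS Hamiltonian is gapless, compactness of $\T^D$ gives a momentum $k_0$ with $\varepsilon(k_0)=0$. Then \eqref{eq:quad} provides excited states with the quadratic dispersion conjectured in \cite{MSW1}. Part (ii) excludes linear Goldstone modes, photons, Dirac cones and quasiparticles with non-zero Fermi velocity, even if they lie above softer excitations. On the edge of a half-plane, \eqref{eq:quad} holds on both sides of $k_0$, so a gapless edge spectrum is neither linear nor one-sided.

Many soft excitations can carry any momentum at almost no cost. This gives a dichotomy.

\begin{cor}[The spectrum of a gapless ground state]\label{cor:full}
Consider a spin system on $\Z^D\times F$, where $F\subset\Z^{D'}$, whose interaction is $\Z^D$-invariant and satisfies Assumption \ref{as:int}. Let $\omega$ be a $\Z^D$-invariant state with $\omega(h_X)=0$ for all $X$. Suppose that $\omega$ is ergodic under $\Z^D$, which holds if it is pure. Then either its GNS Hamiltonian has a gap above its kernel, or
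\[
\Sigma=\T^D\times[0,\infty).
\]
\end{cor}

In particular, every gapless ground state of this kind has Landau critical velocity zero.

\begin{rmk}\label{rmk:main}
The Heisenberg ferromagnet shows that the exponents in Theorems \ref{thm:cone} and \ref{thm:disp} are optimal. Some decay of the interaction is necessary, since the ferromagnet with couplings $|x-y|^{-D-1}$ is frustration-free and its magnons have energy of order $|k|$.

If $H$ has a gap $\gamma$, then \eqref{eq:gauss} with $\zeta=r/(v\sqrt{2\gamma})$ gives exponential decay of correlations at rate $\min\{\sqrt{\gamma/2}/v,\mu/2\}$. Up to a polynomial prefactor, this recovers the bound of \cite{GH}, and it extends it to exponentially decaying interactions.

We also note what is not proved. The conjecture in \cite{MSW1} is formulated on tori of size $l$, with a finite-size term $O(l^{-2})$. We prove its infinite-volume form and make no claim about that term. Theorem \ref{thm:cone} concerns low total energy, and gives no useful bound at positive energy density.
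\end{rmk}

\section{Proof strategy}

\subsection{Reduction to a one-body operator}

Let $q_X=h_X^{1/2}$ and $\cK=\ell^2(\cX;\cH)$. We think of $\eta=(\eta_X)_{X\in\cX}\in\cK$ as the wave function of one particle on $\cX$ with internal space $\cH$. Define
\[
Q:\Dom H^{1/2}\to\cK,\qquad(Q\psi)_X=q_X\psi .
\]
Then $\ip{Q\phi}{Q\psi}=\ip{H^{1/2}\phi}{H^{1/2}\psi}$, and $\|(Q\psi)_X\|^2$ is the energy of $\psi$ in the term $X$. Functions on $\cX$ act on $\cK$ by multiplication.

All of our results rest on the next lemma.

\begin{lm}[One-body lift]\label{lm:lift}
There is a self-adjoint operator $L\geq0$ on $\cK$ with the following properties.
\begin{itemize}
\item[(a)] For every bounded Borel function $g$ and every $\psi\in\Dom H^{1/2}$,
\begin{equation}\label{eq:inter}
g(L)\,Q\psi=Q\,g(H)\psi .
\end{equation}
\item[(b)] Bounded functions on $\cX$ preserve $\Dom L$. If $f$ is bounded and slowly varying, then $V=[f,L]$ extends to a bounded anti-self-adjoint operator, and
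\begin{equation}\label{eq:V}
|\ip{\eta}{V\eta}|\leq v\,\|L^{1/2}\eta\|\,\|\eta\|,\qquad\eta\in\Dom L .
\end{equation}
\item[(c)] For such $f$ and for $0\leq\lambda\leq\mu$,
\begin{equation}\label{eq:Taylor}
L_\lambda:=e^{\lambda f}Le^{-\lambda f}=L+\lambda V+R_\lambda,\qquad\|R_\lambda\|\leq\tfrac14v^2\lambda^2 .
\end{equation}
\end{itemize}
\end{lm}

The important feature is the factor $\|L^{1/2}\eta\|$ in \eqref{eq:V}: the velocity operator is small on states of low energy. We construct $L$ in Section \ref{sec:lift}. The rest of this section derives the main results from the lemma.

\subsection{Off-diagonal bounds}

\begin{prop}\label{pr:off}
Let $\psi$ and $\phi$ be localized in $S$ and $S'$. Set $r=\dist(S,S')$ and $C_0=J\sqrt{|S||S'|}\,\|\phi\|\|\psi\|$.
\begin{itemize}
\item[(a)] If $\Re\zeta>0$ and $0\leq\lambda\leq\mu$, then
\[
|\ip{\phi}{He^{-\zeta H}\psi}|\leq C_0\exp\big(-\lambda r+\tfrac12v^2\lambda^2T(\zeta)\big).
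\]
\item[(b)] If $w\in\mathbb C$ and $m:=\Im w\in(0,4\sqrt J\,]$, then
\[
|\ip{\phi}{H(H-w^2)^{-1}\psi}|\leq\frac{2C_0}{m^2}\exp\Big(-\frac{mr}{2v}\Big).
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $f(X)=\min\{\dist(X,S),r\}$ and $0\leq\lambda\leq\mu$. The vector $Q\psi$ is supported on sets that meet $S$, where $f=0$. The vector $Q\phi$ is supported on sets $X$ that meet $S'$, where $f(X)\geq r-\diam X$. By \eqref{eq:J},
\[
\|e^{\lambda f}Q\psi\|^2\leq J|S|\,\|\psi\|^2,\qquad\|e^{-\lambda f}Q\phi\|^2\leq e^{-2\lambda r}J|S'|\,\|\phi\|^2 .
\]
Together with \eqref{eq:inter}, this gives for bounded $g$
\begin{equation}\label{eq:reduce}
|\ip{\phi}{Hg(H)\psi}|=|\ip{Q\phi}{g(L)Q\psi}|\leq C_0\,e^{-\lambda r}\,\|e^{\lambda f}g(L)e^{-\lambda f}\| .
\end{equation}
We bound the last norm through the numerical range of $L_\lambda$. For a unit vector $\eta\in\Dom L$, \eqref{eq:V} and \eqref{eq:Taylor} give
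\begin{equation}\label{eq:range}
\ip{\eta}{L_\lambda\eta}=\alpha+i\beta+\rho,\qquad\alpha\geq0,\quad|\beta|\leq2y\sqrt\alpha,\quad|\rho|\leq y^2,
\end{equation}
where $\beta$ is real and $y:=v\lambda/2$.

(a) Write $\zeta=\tau+it$. By \eqref{eq:range},
\[
\Re\big(\zeta\ip{\eta}{L_\lambda\eta}\big)\geq\tau\alpha-2|t|y\sqrt\alpha-|\zeta|y^2\geq-\Big(\frac{t^2}{\tau}+|\zeta|\Big)y^2\geq-2y^2T(\zeta).
\]
For $\eta\in\Dom L$, the vector $\eta(s)=e^{\lambda f}e^{-s\zeta L}e^{-\lambda f}\eta$ solves $\eta'=-\zeta L_\lambda\eta$. Hence $\frac{d}{ds}\|\eta(s)\|^2\leq4y^2T(\zeta)\|\eta(s)\|^2$, and
\[
\|e^{\lambda f}e^{-\zeta L}e^{-\lambda f}\|\leq e^{2y^2T(\zeta)}=e^{v^2\lambda^2T(\zeta)/2}.
\]
We insert this in \eqref{eq:reduce}.

(b) Take $\lambda=m/(2v)$. Then $\lambda\leq\mu$ by \eqref{eq:v}, and $y=m/4$. Write $\alpha+i\beta=\xi^2$. By \eqref{eq:range},
\[
(\Im\xi)^2=\tfrac12\big(\sqrt{\alpha^2+\beta^2}-\alpha\big)\leq\tfrac12\big(\sqrt{\alpha^2+4y^2\alpha}-\alpha\big)\leq y^2 .
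\]
Therefore
\[
|\ip{\eta}{L_\lambda\eta}-w^2|\geq|\xi-w|\,|\xi+w|-y^2\geq(m-y)^2-y^2=\tfrac12m^2 .
\]
The operator $L_\lambda$ is similar to $L\geq0$, and $w^2\notin[0,\infty)$. So $L_\lambda-w^2$ is invertible, and its inverse has norm at most $2/m^2$. Again we apply \eqref{eq:reduce}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone} and Corollary \ref{cor:limit} assuming Lemma \ref{lm:lift}}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
(i) By approximation, we may assume that $\psi$ has bounded spectral support. By \eqref{eq:inter}, $\eta_t:=Q\psi_t=e^{-itL}Q\psi$ lies in $\Dom L$, and
\[
\|\eta_t\|=\|H^{1/2}\psi\|,\qquad\|L^{1/2}\eta_t\|=\|H\psi\|.
\]
We have $\sum_Xf(X)\ip{\psi_t}{h_X\psi_t}=\ip{\eta_t}{f\eta_t}$. Its time derivative is $-i\ip{\eta_t}{V\eta_t}$, so \eqref{eq:speed} follows from \eqref{eq:V}. For the last statement, use $\|H\psi\|\leq\sqrt E\,\|H^{1/2}\psi\|$.

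(ii) We write
\[
\ip{\phi}{(1-e^{-\zeta H})\psi}=\zeta\int_0^1\ip{\phi}{He^{-s\zeta H}\psi}\,ds
\]
and note that $T(s\zeta)\leq T(\zeta)$. We apply Proposition \ref{pr:off}(a) with $\lambda=\min\{r/(v^2T(\zeta)),\mu\}$. For this choice the exponent is at most $-\lambda r/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Fix $x\neq y$ and $\tau>0$, and apply \eqref{eq:gauss} with $\zeta=\tau t_n$. The prefactor is polynomial in $n$. The exponential is at most $\exp(-cn^{\min\{2-z,1\}})$ for some $c>0$ and all large $n$. Thus
\[
G(x,y;\tau)=\lim_{n\to\infty}\ip{\psi_n(x)}{\psi_n(y)},
\]
which does not depend on $\tau$. The case $x=y$ follows by continuity.
\end{proof}

\subsection{Tilted marginals and the proof of Theorem \ref{thm:disp}}

Fix a vector $\psi$ localized in $S$, and write $\nu=\nu_\psi$. This is a finite measure. We project $\nu$ onto momentum space along tilted lines, and show that the result depends analytically on the tilt.

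Fix $0<E_1\leq16J$, and set
\[
g(E)=\max\{E_1-E,0\}^{D+2},\qquad a_*=\frac1{8v\sqrt{E_1}} .
\]
For $a\in\R^D$, let $\nu^a$ be the image of the measure $g(E)\,d\nu(k,E)$ under the map
\[
(k,E)\mapsto k-(E_1-E)a\in\T^D .
\]

\begin{lm}[Tilted marginals]\label{lm:tilt}
There is a bounded continuous function $I(k,a)$ on $\T^D\times\{a\in\mathbb C^D:|a|<a_*\}$, holomorphic in $a$, such that $d\nu^a(k)=I(k,a)\,dk$ for real $a$.
\end{lm}

\begin{proof}
For $x\in\Z^D$ and $a\in\mathbb C^D$, set
\[
c_x(a)=\int e^{-ik\cdot x}\,e^{i(E_1-E)a\cdot x}\,g(E)\,d\nu(k,E).
\]
These are entire functions of $a$. For real $a$ they are the Fourier coefficients of $\nu^a$. It is enough to prove that
\begin{equation}\label{eq:summable}
\sum_{x\in\Z^D}\ \sup_{|a|<a_*}|c_x(a)|<\infty,
\end{equation}
because we can then take $I(k,a)=(2\pi)^{-D}\sum_xe^{ik\cdot x}c_x(a)$.

For every $E\geq0$, Cauchy's formula gives
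\[
e^{i(E_1-E)a\cdot x}g(E)=\frac1{2\pi i}\oint_{|\sigma|=E_1}\frac{(E_1-\sigma)^{D+2}\,e^{i(E_1-\sigma)a\cdot x}}{\sigma-E}\,d\sigma .
\]
This includes $E=E_1$, where both sides vanish. We parametrize the circle by $\sigma=w^2$, with $w=\sqrt{E_1}\,e^{i\varphi/2}$ and $0<\varphi<2\pi$. With $m=\Im w$, we have
\begin{equation}\label{eq:circle}
0<m\leq4\sqrt J,\qquad|E_1-\sigma|=2\sqrt{E_1}\,m,\qquad|\sigma-E|\geq m^2 .
\end{equation}
So the integrand is bounded uniformly in $E$, and Fubini's theorem yields
\[
c_x(a)=-\frac1{2\pi i}\oint_{|\sigma|=E_1}(E_1-\sigma)^{D+2}\,e^{i(E_1-\sigma)a\cdot x}\,\ip{U_{-x}\psi}{H(H-\sigma)^{-1}\psi}\,d\sigma .
\]
The vector $U_{-x}\psi$ is localized in $S-x$, and $\dist(S,S-x)\geq|x|-\diam S$. By Proposition \ref{pr:off}(b), the inner product is at most $Cm^{-2}e^{-m|x|/(2v)}$ in modulus. Here and below, $C$ does not depend on $x$, $a$ or $\sigma$. For $|a|<a_*$, \eqref{eq:circle} gives
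\[
|e^{i(E_1-\sigma)a\cdot x}|\leq e^{m|x|/(4v)} .
\]
Hence the integrand is at most $Cm^De^{-m|x|/(4v)}$. The sum of this quantity over $x\in\Z^D$ is bounded uniformly in $m\in(0,4\sqrt J\,]$, which proves \eqref{eq:summable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disp}]
(i) Let $k_1\in\T^D$, and let $0<E_1\leq16J$ satisfy $E_1<\varepsilon_\psi(k_1)$. The closed set $\supp\nu$ misses $\{k_1\}\times[0,E_1]$. It therefore misses $\{|k-k_1|<2\delta\}\times[0,E_1]$ for some $\delta>0$.

Let $\mathcal B=\{|k-k_1|<\delta\}$. For real $a$ with $|a|<\min\{\delta/E_1,a_*\}$, we have $\nu^a(\mathcal B)=0$, so $I(k,a)=0$ for $k\in\mathcal B$. By the identity theorem, $I(k,a)=0$ for $k\in\mathcal B$ and \emph{all} $|a|<a_*$. Since $g>0$ on $[0,E_1)$, the measure $\nu$ vanishes on the relatively open set
\[
\{(k,E):0\leq E<E_1,\ k-(E_1-E)a\in\mathcal B\}
\]
for every real $a$ with $|a|<a_*$. A point $(k,E)$ with $|k-k_1|<a_*(E_1-E)$ belongs to one of these sets. This shows that
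\[
\varepsilon_\psi(k)\geq E_1-8v\sqrt{E_1}\,|k-k_1|\qquad\text{for all }k .
\]

Put $b=\min\{\sqrt{\varepsilon_\psi},4\sqrt J\}$, and suppose that $b(k_1)>b(k)$. Letting $E_1\uparrow b(k_1)^2$, we obtain
\[
b(k_1)^2-b(k)^2\leq8v\,b(k_1)\,|k-k_1| .
\]
Dividing by $b(k_1)+b(k)$ shows that $b$ is $8v$-Lipschitz. If $b(k_0)=0$ and $|k-k_0|<\mu/4$, then $b(k)<4\sqrt J$, and \eqref{eq:quad} follows.

The infimum of the functions $b$ over all localized $\psi$ is again $8v$-Lipschitz. As it is continuous, taking the closure in the definition of $\Sigma$ does not lower it. So it equals $\min\{\sqrt\varepsilon,4\sqrt J\}$.

(ii) Suppose that the inequality fails at some point. By continuity there are a ball $\cO'\subset\cO$ and a number $E_1\leq16J$ such that
\[
e<E_1\quad\text{and}\quad|\nabla e|>8v\sqrt{E_1}\qquad\text{on }\cO'.
\]
Choose $\psi$ such that $\nu=\nu_\psi$ charges the graph of $e$ over $\cO'$. By Lemma \ref{lm:tilt} with $a=0$, the restriction of $g\,d\nu$ to this graph projects to an absolutely continuous measure $p(k)\,dk$, which is non-zero. Let $k_*\in\cO'$ be a Lebesgue point of $p$ with $p(k_*)>0$, and set
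\[
a=-\frac{\nabla e(k_*)}{|\nabla e(k_*)|^2},\qquad\Psi(k)=k-(E_1-e(k))\,a .
\]
Then $|a|<a_*$, and the derivative of $\Psi$ at $k_*$ annihilates $a$. Let $\mathcal B_\delta$ be the closed ball of radius $\delta$ around $k_*$. Since the derivative is singular, $\Psi(\mathcal B_\delta)$ has volume $o(\delta^D)$ as $\delta\to0$. On the other hand, for some $c>0$ and all small $\delta$,
\[
\nu^a(\Psi(\mathcal B_\delta))\geq\int_{\mathcal B_\delta}p(k)\,dk\geq c\,\delta^D .
\]
This contradicts the boundedness of the density of $\nu^a$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:full}}

We first check that $\Sigma+\Sigma\subset\Sigma$. This is the classical additivity of the energy-momentum spectrum; see \cite{BDN} for energy-momentum transfer in spin systems.

By \eqref{eq:J} and the Lieb--Robinson bound, the space-time translations $\alpha_{x,t}$ act as a strongly continuous group on the quasi-local algebra \cite{NOS}. In the GNS representation they are implemented by $U_xe^{itH}$, which fixes the cyclic vector $\Omega$. The set $\Sigma$ is closed, and its points of positive energy are dense in it. It therefore suffices to add two points $p_1,p_2\in\Sigma$ of positive energy.

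Let $N_j$ be a small compact neighborhood of $p_j$. We smear a local observable $A_j$ over space-time with an integrable function whose Fourier transform is supported in $N_j$ and is non-zero at $p_j$. This gives a quasi-local operator $\tilde A_j$ that changes energy-momentum by an element of $N_j$. Local vectors are dense, so we can choose $A_j$ with $\tilde A_j\Omega\neq0$. The vector $\alpha_{x,0}(\tilde A_1)\tilde A_2\Omega$ has spectral support in $N_1+N_2$, and its squared norm is
\[
\omega\big(\tilde A_2^*\,\alpha_{x,0}(\tilde A_1^*\tilde A_1)\,\tilde A_2\big).
\]
By asymptotic commutativity and ergodicity, the average of this expression over $x$ in large boxes tends to $\|\tilde A_1\Omega\|^2\|\tilde A_2\Omega\|^2>0$. So the vector is non-zero for some $x$. Shrinking the neighborhoods gives $p_1+p_2\in\Sigma$.

Now suppose that there is no gap. Then there are points $(k_j,E_j)\in\Sigma$ with $E_j>0$ and $E_j\to0$. By compactness, $\varepsilon(k_0)=0$ for some $k_0$. Given $k\in\T^D$ and $n\geq1$, choose $\theta_n\in\R^D$ with $n(k_0+\theta_n)=k$ in $\T^D$ and $|\theta_n|\leq\pi\sqrt D/n$. Additivity and \eqref{eq:quad} give, for large $n$,
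\[
\varepsilon(k)\leq n\,\varepsilon(k_0+\theta_n)\leq\frac{64\pi^2Dv^2}{n}.
\]
Hence $\T^D\times\{0\}\subset\Sigma$. Finally, let $E>0$ and $n_j=\lceil E/E_j\rceil$. Then
\[
(k,n_jE_j)=n_j(k_j,E_j)+(k-n_jk_j,0)\in\Sigma,
\]
and $n_jE_j\to E$. Thus $(k,E)\in\Sigma$. \qed

\section{The one-body lift}\label{sec:lift}

It remains to prove Lemma \ref{lm:lift}. The idea is to commute $q_X$ through $H$. The terms disjoint from $X$ commute with $q_X$ and act as a potential for the particle at $X$. A term $h_Y$ that meets $X$ gives $q_Xh_Y\psi=q_Xq_Y(q_Y\psi)$, which is a hop from $Y$ to $X$. Formally,
\begin{equation}\label{eq:formal}
(L\eta)_X=\sum_{Y:\,Y\cap X=\emptyset}h_Y\,\eta_X+\sum_{Y:\,Y\cap X\neq\emptyset}q_Xq_Y\,\eta_Y .
\end{equation}

\subsection{The potential and the hopping term}

For $X\in\cX$, the sum $W_X=\sum_{Y\cap X\neq\emptyset}h_Y$ converges in norm by \eqref{eq:J}. The operator $H^X=H-W_X$ is self-adjoint on $\Dom H$, and its quadratic form is $\sum_{Y\cap X=\emptyset}\|q_Y\psi\|^2$. It is the strong resolvent limit of finite sums that commute with $q_X$. Hence $q_X$ preserves $\Dom H$ and commutes with $H^X$ there. We define the self-adjoint operator
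\[
L_{\mathrm{pot}}=\bigoplus_{X\in\cX}H^X\qquad\text{on }\cK .
\]
It commutes with all bounded functions on $\cX$.

For a complex function $\chi$ on pairs of intersecting sets, let
\[
(B[\chi]\eta)_X=\sum_{Y:\,Y\cap X\neq\emptyset}\chi(X,Y)\,q_Xq_Y\,\eta_Y .
\]

\begin{lm}\label{lm:schur}
If $|\chi(X,Y)|\leq e^{\mu(\diam X+\diam Y)}$ for all intersecting $X$ and $Y$, then $\|B[\chi]\|\leq J$.
\end{lm}

\begin{proof}
Set $b_X=e^{\mu\diam X}\|q_X\|$. Every intersecting pair shares a site, so
\[
|\ip{\xi}{B[\chi]\eta}|\leq\sum_{u\in\Gamma}\Big(\sum_{X\ni u}b_X\|\xi_X\|\Big)\Big(\sum_{Y\ni u}b_Y\|\eta_Y\|\Big).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:J},
\[
\sum_{u}\Big(\sum_{X\ni u}b_X\|\xi_X\|\Big)^2\leq\sum_uJ\sum_{X\ni u}\frac{\|\xi_X\|^2}{|X|}=J\|\xi\|^2 ,
\]
and likewise for $\eta$. Applying Cauchy--Schwarz in $u$ finishes the proof.
\end{proof}

The operator $B[1]$ is bounded and symmetric. So
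\[
L:=L_{\mathrm{pot}}+B[1]
\]
is self-adjoint on $\Dom L_{\mathrm{pot}}$. This is the precise meaning of \eqref{eq:formal}.

\subsection{Positivity}

\begin{lm}\label{lm:pos}
We have $L\geq0$.
\end{lm}

\begin{proof}
The finitely supported $\eta$ with all $\eta_X\in\Dom H$ form a core for $L$. For such $\eta$, summing over ordered pairs,
\[
\ip{\eta}{L\eta}=\sum_{X\cap Y=\emptyset}\|q_Y\eta_X\|^2+\sum_{X\cap Y\neq\emptyset}\ip{q_X\eta_X}{q_Y\eta_Y}.
\]
We complete the second sum to a sum over all pairs and subtract the disjoint ones. If $X\cap Y=\emptyset$, then $q_X$ and $q_Y$ commute, so $\ip{q_X\eta_X}{q_Y\eta_Y}=\ip{q_Y\eta_X}{q_X\eta_Y}$. This gives
\[
\ip{\eta}{L\eta}=\Big\|\sum_Xq_X\eta_X\Big\|^2+\frac12\sum_{X\cap Y=\emptyset}\|q_Y\eta_X-q_X\eta_Y\|^2\geq0 .\qedhere
\]
\end{proof}

The two squares are the divergence and the curl of $\eta$, which explains the analogy with the Laplacian on one-forms.

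\subsection{Proof of Lemma \ref{lm:lift}}

(a) Let $\phi\in\Dom H^{3/2}$. For every $X$,
\[
q_XH\phi=H^Xq_X\phi+q_XW_X\phi=H^X(Q\phi)_X+(B[1]Q\phi)_X .
\]
Both $QH\phi$ and $B[1]Q\phi$ belong to $\cK$. Hence $Q\phi\in\Dom L_{\mathrm{pot}}$ and $LQ\phi=QH\phi$. Taking $\phi=(H-\sigma)^{-1}\psi$, with $\psi\in\Dom H^{1/2}$ and $\sigma\notin\R$, we find
\[
(L-\sigma)^{-1}Q\psi=Q(H-\sigma)^{-1}\psi .
\]
So the bounded operator $Q(1+H)^{-1/2}$ intertwines the resolvents of $H$ and $L$. By the spectral theorem it intertwines all bounded Borel functions of them, which is \eqref{eq:inter}.

(c) Let $f$ be bounded and slowly varying, and put $\Delta(X,Y)=f(X)-f(Y)$. Bounded functions commute with $L_{\mathrm{pot}}$ and so preserve $\Dom L$. Thus $V=[f,L]=B[\Delta]$, which is anti-self-adjoint. For \emph{complex} $\lambda$ with $|\lambda|\leq\mu$,
\begin{equation}\label{eq:complex}
e^{\lambda f}Le^{-\lambda f}=L+\lambda V+R_\lambda,\qquad R_\lambda=B\big[e^{\lambda\Delta}-1-\lambda\Delta\big].
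\end{equation}
The exponential series shows that
\[
|\Delta|\leq\mu^{-1}e^{\mu|\Delta|},\qquad|e^{\lambda\Delta}-1-\lambda\Delta|\leq\frac{|\lambda|^2}{\mu^2}\,e^{\mu|\Delta|}.
\]
On intersecting pairs we have $|\Delta|\leq\diam X+\diam Y$. Lemma \ref{lm:schur} and \eqref{eq:v} therefore give
\begin{equation}\label{eq:norms}
\|V\|\leq\frac J\mu=\frac{v^2\mu}4,\qquad\|R_\lambda\|\leq\frac{J|\lambda|^2}{\mu^2}=\frac{v^2|\lambda|^2}4 .
\end{equation}
This proves \eqref{eq:Taylor}.

(b) Only \eqref{eq:V} is left. Let $\eta\in\Dom L$ be a unit vector. Set $\alpha=\ip{\eta}{L\eta}\geq0$ and $\beta=\ip{\eta}{iV\eta}\in\R$. For real $\theta$, the operator $e^{i\theta f}Le^{-i\theta f}$ is unitarily equivalent to $L$, so it is non-negative by Lemma \ref{lm:pos}. With $\lambda=i\theta$, \eqref{eq:complex} and \eqref{eq:norms} give
\[
\alpha+\theta\beta+\tfrac14v^2\theta^2\geq0\qquad\text{for }|\theta|\leq\mu .
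\]
The same inequality holds for $|\theta|>\mu$, because then $|\beta|\leq\|V\|\leq v^2|\theta|/4$. A non-negative quadratic polynomial has non-positive discriminant. Hence $\beta^2\leq v^2\alpha$, which is \eqref{eq:V}. \qed

\end{document}
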